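\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumerate}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Limit profiles and flatness of stable nonlocal minimal cones]
{Limit profiles and flatness of stable nonlocal \\ minimal cones up to dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the nonlocal minimal surface equation
\[
\mathrm{P.V.}\int_{\R^N}\frac{\chi_{\R^N\setminus E}(y)-\chi_E(y)}{|x-y|^{N+s}}\,dy=0
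\quad\text{for } x\in\partial E,
\]
where $s\in(0,1)$. We study the limit profiles, as $s\to1$, of the sheets of a stable solution and of the gaps between them. We deduce that for $3\le N\le7$ and $s$ close to $1$, every stable cone which is smooth outside its vertex is a half-space. The range of dimensions is optimal, and the result was previously known for $N=3,4$. As a consequence, De Giorgi's conjecture holds for $(-\Delta)^{s/2}u=u-u^3$ up to dimension eight when $s<1$ is close to $1$.
\end{abstract}

\maketitle

\section{Introduction}
Let $N\ge3$, $s\in(0,1)$ and $K(x)=|x|^{-N-s}$. The subject of this paper is the nonlocal minimal surface equation
\begin{equation}\label{main-eq}
H_s[E](x):=\mathrm{P.V.}\int_{\R^N}\big(\chi_{\R^N\setminus E}-\chi_E\big)(y)\,K(x-y)\,dy=0
\quad\text{for } x\in\partial E\cap\Omega,
\end{equation}
where $\Omega\subset\R^N$ is open. It is satisfied by the critical points of the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}, which describes interfaces in phase transitions with long range interactions.

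We always assume that $\partial E\cap\Omega$ is a smooth embedded hypersurface, with $E$ locally on exactly one side of it. We also assume that $E$ has locally finite perimeter in $\R^N$ and that its reduced boundary $\Sigma$ satisfies $\int_\Sigma(1+|y|)^{-N-s}<\infty$. No estimate below depends on the value of this integral. We denote the outer unit normal by $\nu$. We say that $E$ is a \emph{stable $s$-minimal set in $\Omega$} if \eqref{main-eq} holds and
\begin{equation}\label{stable}
\iint_{\Sigma\times\Sigma}|\nu(x)-\nu(y)|^2f(x)^2K(x-y)
\le\iint_{\Sigma\times\Sigma}(f(x)-f(y))^2K(x-y)
\end{equation}
for all Lipschitz functions $f$ with compact support in $\Sigma\cap\Omega$. This inequality says that the second variation of the fractional perimeter is nonnegative \cite{DPW, FFMMM}. By a \emph{regular stable cone} we mean a cone $E$ with vertex $0$ and $\partial E\setminus\{0\}\neq\emptyset$ which is a stable $s$-minimal set in $\R^N\setminus\{0\}$.

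For the classical perimeter, Simons \cite{Sim} proves that such cones are flat when $3\le N\le7$. The nonlocal counterpart of his theorem is the missing step in the regularity theory of stable and min-max $s$-minimal surfaces \cite{CFS}, and in the classification of stable solutions to the fractional Allen-Cahn equation \cite{CCS2}. Let $N_s^*$ be the least dimension $N\ge3$ in which there is a regular stable cone other than a half-space. It is conjectured that $N_s^*=8$ for $s$ close to $1$; see \cite{CFS}.

For \emph{minimizing} cones, flatness is proved by Savin and Valdinoci \cite{SV} when $N=2$, and by Caffarelli and Valdinoci \cite{CV} when $N\le7$ and $s$ is close to $1$. The compactness argument of \cite{CV} does not apply to stable sets. These have no area bound uniform in $s$, and many sheets may collapse onto each other as $s\to1$. For $s$ close to $1$, regular stable cones are shown to be flat by Cabr\'e, Cinti and Serra \cite{CCS1} when $N=3$, and by Chan, Dipierro, Serra and Valdinoci \cite{CDSV} when $N=4$. To our knowledge, the cases $N=5,6,7$ have remained open.

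In the opposite direction, D\'avila, del Pino and Wei \cite{DPW} find stable Lawson cones in $\R^7$ for small $s$, and Palatucci \cite{Pa} exhibits a minimizing Lawson cone in $\R^7$. See \cite{GQWZ} for more on the stability of this family. The Simons cone in $\R^8$ is proved to be minimizing by Novaga and Paolini \cite{NP} for $s$ close to $1$, and by del Pino and Wei \cite{PW} for every $s$. Hence $N_s^*\le8$.

Our main result settles the conjecture.
\begin{thm}[Flatness of stable cones]\label{thm-cone}
There exists $s_*\in(0,1)$ such that for $s\in(s_*,1)$ and $3\le N\le7$, every regular stable cone in $\R^N$ is a half-space. Consequently $N_s^*=8$ for $s\in(s_*,1)$.
\end{thm}
\begin{remark}
By the examples above, flatness fails for $N=8$, and the restriction on $s$ cannot be dropped for $N=7$. Our proof is by compactness and gives no explicit value of $s_*$.
\end{remark}

The proof rests on an estimate which is uniform as $s\to1$. Let $A$ be the second fundamental form of $\Sigma$. For $x\in\Sigma\cap\Omega$, let $\delta(x)\in(0,\infty]$ be the supremum of all $r$ such that neither of the open balls $B_r(x\pm r\nu(x))$ meets $\partial E$. We define
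\[
\Theta(x):=|A(x)|+\frac{\sqrt{1-s}}{\delta(x)}.
\]
This function is locally bounded on $\Sigma\cap\Omega$ and scales like a curvature.

\begin{thm}[Curvature and separation]\label{thm-est}
There exist $s_0\in(0,1)$ and $C>0$ such that the following hold for every $s\in(s_0,1)$:
\begin{enumerate}[$(i)$]
\item if $3\le N\le6$ and $E$ is a stable $s$-minimal set in $B_1$, then $\Theta\le C$ on $\Sigma\cap B_{1/2}$;
\item if $3\le N\le7$ and $E$ is a regular stable cone, then $\Theta(x)\le C/|x|$ on $\Sigma\setminus\{0\}$.
\end{enumerate}
\end{thm}
For $N=3$, the curvature and separation bounds in $(i)$ are due to \cite{CDSV}, where the order $\sqrt{1-s}$ is also shown to be optimal.

Combining Theorem \ref{thm-cone} with the reduction of \cite{CCS2}, we obtain the stability conjecture and De Giorgi's conjecture for orders slightly less than one.
\begin{cor}\label{cor-dg}
Let $s\in(s_*,1)$ and let $u:\R^N\to(-1,1)$ solve
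\begin{equation}\label{ac}
(-\Delta)^{s/2}u=u-u^3\quad\text{in }\R^N.
\end{equation}
Assume either that $N\le7$ and $u$ is stable, or that $N\le8$ and $\partial_{x_N}u>0$. Then $u$ is a function of one Euclidean variable.
\end{cor}
Here $u$ is called stable if $(-\Delta)^{s/2}+3u^2-1\ge0$ on $C_c^\infty(\R^N)$. Nothing is assumed about the limits of $u$ as $x_N\to\pm\infty$. The results of \cite{CCS2, CDSV} give these two statements for $N\le4$ and $N\le5$ respectively. For the local Allen-Cahn equation, they are the subject of the recent preprint \cite{OAI}, which we do not use.

Our plan is the one followed by Seok \cite{Se} for the Choquard equation. One sends the order of the kernel to an endpoint at which the problem becomes local, and identifies the limit profiles. The rigidity of the limit problem is then carried back by applying it to a normalized sequence of counterexamples. Here there are two profiles. A single sheet tends to a stable minimal hypersurface. The gap between two adjacent sheets, divided by $\sqrt{1-s}$, either diverges or tends to a positive function $u$ of $N-1$ variables such that
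\begin{equation}\label{limit-eq}
\Delta u\le\frac4u,\qquad \int\frac{4}{u^2}\,\varphi^2\le\int|\nabla\varphi|^2\quad\text{for all test functions }\varphi.
\end{equation}
No such function exists when $N\le7$.

Several ingredients come from earlier work. The scale $\sqrt{1-s}$ and the interaction law between sheets appear in \cite{DPW} and \cite{CDSV}. The combination of sheet separation with the classical stable Bernstein theorem is the strategy of \cite{CDSV}. It goes back to Wang and Wei \cite{WW} and Chodosh and Mantoulidis \cite{CM} for the Allen-Cahn equation, as does the reduction to a single gap. The test functions which we apply to \eqref{limit-eq} are of the type used by Meadows \cite{Me} and Farina \cite{Fa}.

Two points let us reach the optimal dimension. First, we blow up the curvature and the separation at the same time, through $\Theta$. Thus we never need to analyze sheets which are much closer than $\sqrt{1-s}$. Second, however many other sheets are present, they contribute to both inequalities in \eqref{limit-eq} with the favorable sign. Thus the two constants there are equal.

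Section 2 contains the known results which we quote and a Liouville lemma for \eqref{limit-eq}. The two limit profiles are studied in Sections 3 and 4. We prove Theorem \ref{thm-est} in Section 5, and Theorem \ref{thm-cone} and Corollary \ref{cor-dg} in Section 6.

\section{Auxiliary results}
Throughout the paper we write
\[
d=N-1,\qquad \sigma=1-s,\qquad \kappa=\frac{2d\,\sigma}{|\Sp^{d-1}|}.
\]
Points of $\R^N$ are written as $(z,t)\in\R^d\times\R$, and $B'_r$ denotes a ball of $\R^d$. The classical mean curvature is $H=\dv_\Sigma\nu$. We shall use the elementary identity
\begin{equation}\label{slice}
\frac{2d}{|\Sp^{d-1}|}\int_{\R^d}\frac{dz}{(|z|^2+t^2)^{(N+1)/2}}=\frac{2}{t^2}.
\end{equation}

If $G=\{t<g(z)\}$ and $g$ is smooth near $z$, then $\kappa H_s[G](z,g(z))=2\cM g(z)$, where
\[
\cM g(z):=\kappa\,\mathrm{P.V.}\int_{\R^d}\Phi\Big(\frac{g(z)-g(z+h)}{|h|}\Big)\frac{dh}{|h|^{d+s}},
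\qquad \Phi(t):=\int_0^t\frac{d\tau}{(1+\tau^2)^{\frac{N+s}2}};
\]
see for instance \cite[Section 1.2]{CC}. If in addition $g$ is globally Lipschitz and $w=\partial_eg$ is a directional derivative, then
\begin{equation}\label{linearized}
\partial_e\cM g(z)=\kappa\,\mathrm{P.V.}\int_{\R^d}\Phi'\Big(\frac{g(z)-g(z+h)}{|h|}\Big)\frac{w(z)-w(z+h)}{|h|^{d+1+s}}\,dh.
\end{equation}
This follows by dominated convergence, after pairing $h$ with $-h$ near the origin.

We need the nonlocal Cordes-Nirenberg estimate, whose constants stay bounded as the order tends to $2$.
\begin{prop}[{\cite[Sections 5 and 6.1]{CS}}]\label{cordes}
There exist $\eta,\alpha\in(0,1)$ and $C>0$, depending only on $d$, with the following property. Let $s\in[3/4,1)$, and let $a(z,h)$ be continuous in $z$ and even in $h$, with $|a-1|\le\eta$. If a smooth bounded function $w$ on $\R^d$ satisfies
\[
\kappa\,\mathrm{P.V.}\int_{\R^d}a(z,h)\frac{w(z)-w(z+h)}{|h|^{d+1+s}}\,dh=f(z)\quad\text{in }B'_1,
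\]
then $\|w\|_{C^{1,\alpha}(B'_{1/2})}\le C\big(\|w\|_{L^\infty(\R^d)}+\|f\|_{L^\infty(B'_1)}\big)$.
\end{prop}

Next is the stable Bernstein theorem. It is trivial for $m=2$. It is proved in \cite{dCP, FS, Po} for $m=3$, in \cite{CL} for $m=4$, in \cite{CLMS} for $m=5$ and in \cite{Ma} for $m=6$.
\begin{prop}\label{bernstein}
For $2\le m\le6$, every complete, connected, two-sided, stable minimal hypersurface immersed in $\R^m$ is a hyperplane.
\end{prop}

The following reduction is used only for Corollary \ref{cor-dg}.
\begin{prop}[\cite{CCS2}]\label{reduction}
Let $s\in(0,1)$ and $n\ge3$. Suppose that for $3\le m\le n$, half-spaces are the only regular stable cones in $\R^m$. Then every stable solution $u:\R^n\to(-1,1)$ of \eqref{ac} is one-dimensional, and so is every solution $u:\R^{n+1}\to(-1,1)$ with $\partial_{x_{n+1}}u>0$.
\end{prop}

We close this section with the rigidity of the limit problem.
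\begin{lemma}\label{liouville}
Let $2\le d\le6$. There is no positive function $u\in C^1(\R^d\setminus\{0\})$ such that
\begin{equation}\label{weak-limit}
-\int\nabla u\cdot\nabla\varphi\le4\int\frac{\varphi}{u}
\qquad\text{and}\qquad
4\int\frac{\varphi^2}{u^2}\le\int|\nabla\varphi|^2
\end{equation}
for all Lipschitz $\varphi\ge0$ with compact support in $\R^d\setminus\{0\}$.
\end{lemma}
\begin{proof}
Suppose that $u$ is such a function. For a Lipschitz $\xi\ge0$ with compact support in $\R^d\setminus\{0\}$, set
\[
X=\int u^{-d}|\nabla u|^2\xi^2,\qquad Y=4\int u^{-d}\xi^2,\qquad Z=\int u^{2-d}|\nabla\xi|^2.
\]
We take $\varphi=u^{1-d}\xi^2$ in the first inequality and $\varphi=u^{1-d/2}\xi$ in the second. This gives
\[
(d-1)X\le Y+2\sqrt{XZ},\qquad Y\le\Big(\frac{d-2}{2}\sqrt X+\sqrt Z\Big)^2.
\]
Since
\begin{equation}\label{dimension}
\frac{(d-2)^2}{4}<d-1\qquad\text{for }2\le d\le6,
\end{equation}
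we get $X\le CZ$ and then $Y\le CZ$. With $\xi=\zeta^{d/2}$, this reads
$\int(\zeta/u)^d\le C\int(\zeta/u)^{d-2}|\nabla\zeta|^2$. By the H\"older inequality,
\[
\int(\zeta/u)^d\le C\int|\nabla\zeta|^d.
\]
For $\zeta(z)=(1-|\log|z||/R)_+$, the right side equals $CR^{1-d}$. Letting $R\to\infty$, we obtain $\int u^{-d}=0$, which is absurd.
\end{proof}

\section{Limit profile of a single sheet as $s\to1$}
In this section and the next, we fix an open set $\Omega\subset\R^N$ and consider $s_j\to1$ and sets $E_j$ with the following property:
\begin{enumerate}
\item[(R)] for every open $\Omega_0\Subset\Omega$ and all large $j$, $E_j$ is a stable $s_j$-minimal set in $\Omega_0$, and $\Theta_j$ is bounded on $\Sigma_j\cap\Omega_0$ independently of $j$.
\end{enumerate}
We often drop the index $j$, which is always assumed to be large. We fix a compact set $\cK\subset\Omega$. The constants $c,C$ and the symbols $O(\cdot)$, $o(1)$ may depend on $\cK$ and on the bounds in (R), but are uniform in $x\in\Sigma_j\cap\cK$.

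Let $x\in\Sigma\cap\cK$, and choose coordinates in which $x=0$ and $\nu(x)=e_N$. Since $|A|$ is bounded, the piece of $\Sigma$ through $x$ is a graph over $B'_{4r_0}$ for some small $r_0>0$ independent of $j$ and $x$. We call it the \emph{sheet} through $x$. Multiplying by a cutoff function, we obtain $g\in C_c^\infty(\R^d)$ whose graph agrees with the sheet over $B'_{3r_0}$ and which satisfies
\[
g(0)=0,\qquad\nabla g(0)=0,\qquad|\nabla g|\le Cr_0,\qquad|D^2g|\le C,
\]
with $C$ independent of $r_0$. Let $G=G_x$ be the subgraph of $g$. Then
\begin{equation}\label{collar}
\chi_E=\chi_G\quad\text{a.e. in }B_{c\sqrt\sigma}\big((z,g(z))\big),\quad\text{for every }z\in B'_{2r_0}.
\end{equation}
Indeed, a point of this ball has the form $y+\tau\nu(y)$, where $y$ is a nearest point of the graph and $|\tau|<c\sqrt\sigma$. By (R), $\delta(y)\ge c\sqrt\sigma$ if $c$ is small. Hence the point lies in both $E$ and $G$ if $\tau<0$, and in neither if $\tau>0$.

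The influence of the other sheets at $x$ is measured by
\begin{align*}
F(x)&:=\kappa\int_{\R^N}(\chi_E-\chi_{G_x})(y)\,K(x-y)\,dy,\\
V(x)&:=-\kappa\int_{\R^N}(\chi_E-\chi_{G_x})(y)\,\nu(x)\cdot\nabla_yK(x-y)\,dy.
\end{align*}
From \eqref{collar} we get
\begin{equation}\label{FV-bound}
|F|\le C\sigma^{1-s/2}\le C\sqrt\sigma,\qquad|V|\le C\sigma^{1-(1+s)/2}\le C.
\end{equation}

\begin{lemma}\label{sheet}
If $r_0$ is fixed small enough, then $\|g\|_{C^{2,\alpha}(B'_{r_0})}\le C$ and
\[
H(x)=F(x)+O(\sigma).
\]
In particular, $|H|\le C\sqrt\sigma$ on $\Sigma\cap\cK$.
\end{lemma}
\begin{proof}
Subtracting $H_s[E]=0$ from $H_s[G]$, we obtain
\begin{equation}\label{graph-eq}
\cM g(z)=\kappa\int_{\R^N}(\chi_E-\chi_G)(y)\,K\big((z,g(z))-y\big)\,dy\quad\text{in }B'_{2r_0}.
\end{equation}
By \eqref{collar}, the gradient of the right side is bounded by $C\sigma^{1-(1+s)/2}\le C$. Thus the integral in \eqref{linearized} is bounded in $B'_{2r_0}$. We replace its coefficient by
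\[
a(z,h):=\Phi'\big(\nabla g(z)\cdot h/|h|\big).
\]
Since $\Phi'$ is even and $\nabla g$, $D^2g$ are bounded, the error is at most
\[
C\sigma\int_{\R^d}\min\{|h|,1\}^2\,|h|^{-d-1-s}\,dh\le C.
\]
The function $a$ is even in $h$, and $|a-1|\le Cr_0^2\le\eta$ for small $r_0$. Proposition \ref{cordes}, rescaled to $B'_{2r_0}$, now bounds each $\partial_eg$ in $C^{1,\alpha}(B'_{r_0})$.

It follows that for $|h|<r_0$,
\[
\Phi\Big(-\frac{g(h)}{|h|}\Big)=-\frac{D^2g(0)h\cdot h}{2|h|}+O(|h|^{1+\alpha}).
\]
The remainder and the region $|h|\ge r_0$ both contribute $O(\sigma)$ to $\cM g(0)$. By the choice of $\kappa$,
\[
\cM g(0)=-r_0^\sigma\,\Delta g(0)+O(\sigma)=H(x)+O(\sigma).
\]
Finally, $\cM g(0)=F(x)$ by \eqref{graph-eq}.
\end{proof}

We next look at $E_j$ on the scale $\sqrt{\sigma_j}$.
\begin{lemma}\label{micro}
Let $x_j\in\Sigma_j\cap\cK$, and rotate so that $\nu(x_j)=e_N$. Along a subsequence, $(E_j-x_j)/\sqrt{\sigma_j}$ converges in $L^1_{\rm loc}$ to $\R^d\times I$, and the boundaries converge locally in $C^1$ with multiplicity one. Here $I\subset\R$ is a union of open intervals whose endpoints are at mutual distance at least $c$, and $0$ is a right endpoint. Moreover, with $m:=\chi_I-\chi_{(-\infty,0)}$,
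\begin{equation}\label{micro-limit}
\frac{H(x_j)}{\sqrt{\sigma_j}}\to2\int_\R\frac{m(t)}{t^2}\,dt,\qquad
V(x_j)\to4\int_\R\frac{m(t)}{t^3}\,dt.
\end{equation}
In particular, $V\ge-o(1)$ on $\Sigma_j\cap\cK$.
\end{lemma}
\begin{proof}
After rescaling, every sheet which meets a fixed ball has radius of order $\sigma^{-1/2}$ and curvature $O(\sqrt\sigma)$. By \eqref{collar}, no other part of the boundary comes within distance $c$ of it. So a subsequence of the boundaries converges, with multiplicity one, to a union of hyperplanes at mutual distance at least $c$. These hyperplanes are parallel, and $\{t=0\}$ is one of them. This proves the first assertion.

The rescaled sets $G_{x_j}$ converge to $\{t<0\}$. Therefore the functions
\[
m_j(y):=(\chi_{E_j}-\chi_{G_{x_j}})(x_j+\sqrt\sigma\,y)
\]
converge to $m(y_N)$ in $L^1_{\rm loc}$. They are bounded and vanish in $B_c$. By scaling,
\[
\frac{F(x_j)}{\sqrt\sigma}=\frac{\kappa}{\sigma^{(1+s)/2}}\int m_jK,\qquad
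V(x_j)=-\frac{\kappa}{\sigma^{(1+s)/2}}\int m_j\,\partial_NK.
\]
Since $\sigma^{\sigma/2}\to1$, the factor in front tends to $2d/|\Sp^{d-1}|$. Now \eqref{micro-limit} follows from dominated convergence, Lemma \ref{sheet}, and the identity \eqref{slice} together with its derivative in $t$.

Because $t\,m(t)\ge0$, the limit of $V(x_j)$ is nonnegative. As the points $x_j$ and the initial subsequence are arbitrary, the last assertion follows.
\end{proof}

We now convert \eqref{stable} into a local inequality. Let $r=\sigma^{1/4}$. We denote by $\cF$ the set of pairs $(x,y)\in\Sigma\times\Sigma$ which cannot be joined by a path of length less than $r$ in the smooth part of $\Sigma$.
\begin{prop}\label{local-stab}
There is a sequence $\ep_j\to0$ such that for every Lipschitz $f\ge0$ on $\Sigma_j$ with support in $\cK$,
\begin{equation}\label{stab-full}
\int_{\Sigma_j}(|A|^2+V)f^2+\kappa\iint_{\cF}f(x)f(y)K(x-y)
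\le(1+\ep_j)\int_{\Sigma_j}|\nabla f|^2+\ep_j\int_{\Sigma_j}f^2.
\end{equation}
Moreover, for every Lipschitz $f$ on $\Sigma_j$ with support in $\cK$,
\begin{equation}\label{stab-short}
\int_{\Sigma_j}|A|^2f^2\le(1+\ep_j)\int_{\Sigma_j}|\nabla f|^2+\ep_j\int_{\Sigma_j}f^2.
\end{equation}
\end{prop}
\begin{proof}
Let $D(x)$ be the intrinsic ball of radius $r$ about $x$. We multiply \eqref{stable} by $\kappa/2$ and split $\Sigma\times\Sigma$ into $\cF$ and its complement $\cF^c$. On the symmetric set $\cF$ we expand the squares, all the resulting integrals being finite. Using $\frac12|\nu(x)-\nu(y)|^2=1-\nu(x)\cdot\nu(y)$, we obtain
\[
\int_\Sigma(P+W)f^2+\kappa\iint_{\cF}f(x)f(y)K(x-y)\le\frac\kappa2\iint_{\cF^c}(f(x)-f(y))^2K(x-y),
\]
where
\begin{align*}
P(x)&=\frac\kappa2\int_{D(x)}|\nu(x)-\nu(y)|^2K(x-y)\,dy,\\
W(x)&=-\kappa\,\nu(x)\cdot\int_{\Sigma\setminus D(x)}\nu(y)K(x-y)\,dy.
\end{align*}
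We estimate $P$, $W$ and the right side in turn.

In the graph coordinates at $x$, the projection of $D(x)$ lies between $B'_{r/2}$ and $B'_r$. For $y=(h,g(h))$, Lemma \ref{sheet} gives $|\nu(x)-\nu(y)|^2=|D^2g(0)h|^2+O(|h|^{2+\alpha})$. Integrating in polar coordinates and using $r^\sigma\to1$, we find $P=|A|^2+o(1)$.

For $W$, we replace $K$ by a smooth kernel which agrees with it outside $B_{c\sqrt\sigma/2}$. By \eqref{collar} and $r\gg\sqrt\sigma$, this changes neither $V$ nor $W$. We apply the divergence theorem in $E$ and in $G$. The two boundary integrals over $D(x)$ cancel, so that
\[
|V(x)-W(x)|\le\kappa\int_{\partial G\setminus D(x)}K(x-y)\,dy\le C\sigma r^{-1-s}\le C\sqrt\sigma.
\]

For the right side, write $y=\gamma(t)$, where $\gamma=\gamma_{x,\theta}$ is the geodesic starting at $x$ with unit velocity $\theta$, and $0<t<r$. Only geodesics which meet the support of $f$ matter, and $|A|\le C$ along them. Thus $|x-\gamma(t)|\ge(1-Cr)t$. By the Gauss equation the sectional curvatures are bounded, so the volume element in geodesic polar coordinates is at most $(1+Cr)t^{d-1}\,dt\,d\theta$. We may assume by approximation that $f$ is smooth. Then
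\[
\big(f(x)-f(\gamma(t))\big)^2\le t\int_0^t\big(\nabla f(\gamma(\tau))\cdot\gamma'(\tau)\big)^2\,d\tau.
\]
The geodesic flow preserves the Liouville measure $d\theta\,dx$. Hence
\[
\int_\Sigma\int_{\Sp^{d-1}}\big(f(x)-f(\gamma_{x,\theta}(t))\big)^2\,d\theta\,dx\le t^2\,\frac{|\Sp^{d-1}|}{d}\int_\Sigma|\nabla f|^2.
\]
The right side is therefore at most
\[
(1+Cr)\,\sigma\int_0^rt^{-s}\,dt\int_\Sigma|\nabla f|^2\le(1+Cr)\int_\Sigma|\nabla f|^2.
\]
This proves \eqref{stab-full}. To get \eqref{stab-short}, we apply \eqref{stab-full} to $|f|$, drop the double integral, use $V\ge-o(1)$ and enlarge $\ep_j$.
\end{proof}

\begin{remark}\label{pointed}
We shall use Lemma \ref{sheet} through the standard compactness theorem for pointed hypersurfaces with uniform local graph bounds, which requires no bound on the area. Suppose that $\Omega=\R^N$ and $0\in\Sigma_j$. Then a subsequence of $(\Sigma_j,0)$ converges to a complete connected immersed hypersurface $L$. This means that every compact domain of $L$ admits, for large $j$, embeddings into $\Sigma_j$ which preserve the base point and converge in $C^2$ to the immersion of $L$. The limit is two-sided because the normals converge. It is minimal, and hence smooth, because $H\to0$. It is stable by \eqref{stab-short}.

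In the same way, if $\Omega=\R^N\setminus\{0\}$ and the $E_j$ are cones, then the links $\Sigma_j\cap\Sp^{d}$, with arbitrary base points, subconverge to complete connected minimal hypersurfaces immersed in $\Sp^d$.
\end{remark}

\section{Limit profile of the gap between two sheets}
We keep the hypothesis (R). Let $U$ be either $\R^d$ or $\R^d\setminus\{0\}$, and suppose that $U\times\{0\}\subset\Omega$. We assume that $\Sigma_j$ contains the graph of a function $g_j$ with $E_j$ immediately below it. Here $g_j$ is defined on any given compact subset of $U$ when $j$ is large, and
\[
g_j\to0\quad\text{in }C^2_{\rm loc}(U).
\]
The gap below this graph is
\[
v_j(z):=\inf\{t>0~|~(z,g_j(z)-t)\in\partial E_j\}\in(0,\infty].
\]
By \eqref{collar}, $v_j\ge c\sqrt{\sigma_j}$ on compact subsets of $U$. When $v_j(z)$ is finite, we write
\[
x_j^+(z)=(z,g_j(z)),\qquad x_j^-(z)=(z,g_j(z)-v_j(z)).
\]

\begin{lemma}\label{harnack}
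Suppose that $v_j(z_j)\to0$ for some points $z_j$ in a compact subset of $U$. Then on every compact subset of $U$ and for large $j$, the function $v_j$ is smooth, $v_j\le Cv_j(z_j)$, and
\begin{equation}\label{gap-eq}
-\dv(a_j\nabla v_j)=H(x_j^+)+H(x_j^-)=O(\sqrt{\sigma_j}),
\end{equation}
where the matrices $a_j$ converge uniformly to the identity. Moreover, a subsequence of $v_j/v_j(z_j)$ converges in $C^1_{\rm loc}(U)$.
\end{lemma}
\begin{proof}
The sheet through $x_j^-(z_j)$ is a disc of fixed size and bounded curvature. Since $\Sigma_j$ is embedded, this disc is disjoint from the graph of $g_j$, so it lies below that graph. Its center is at distance $o(1)$ from the graph. Hence its tangent plane at the center tends to the horizontal one. It therefore contains the graph of a function $g_j^-<g_j$ over $B'_{2\rho}(z_j)$, with $\rho>0$ fixed and with uniform $C^2$ bounds.

We subtract the mean curvature equations of the two graphs. By Lemma \ref{sheet}, the positive function $g_j-g_j^-$ satisfies
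\[
-\dv\big(a_j\nabla(g_j-g_j^-)\big)=O(\sqrt{\sigma_j}),
\]
where $a_j$ is the average of the derivative of $p\mapsto p/\sqrt{1+|p|^2}$ over the segment from $\nabla g_j^-$ to $\nabla g_j$. These matrices are uniformly elliptic and uniformly Lipschitz. The Harnack inequality \cite[Theorems 8.17 and 8.18]{GT} gives
\[
v_j\le g_j-g_j^-\le C\big(v_j(z_j)+\sqrt{\sigma_j}\big)\le Cv_j(z_j)\quad\text{in }B'_\rho(z_j).
\]
The argument can now be repeated at any point of this ball. Since $U$ is connected, finitely many steps give $v_j\le Cv_j(z_j)$ on any compact set.

Thus there is a lower graph $g_j^-$ over $B'_{2\rho}(z)$ through $x_j^-(z)$, for every $z$ in a given compact set. We claim that $v_j=g_j-g_j^-$ in $B'_\rho(z)$. If $v_j<g_j-g_j^-$ at some $z'\in B'_\rho(z)$, then by embeddedness the lower graph through $x_j^-(z')$ stays strictly between $g_j^-$ and $g_j$ over $B'_{2\rho}(z)\cap B'_{2\rho}(z')$. This contradicts the definition of $v_j(z)$, and the claim follows.

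So $v_j$ is smooth. Since $E_j$ lies below the upper graph and above the lower one, we obtain \eqref{gap-eq}. As $v_j\to0$ with bounded second derivatives, we have $\nabla v_j\to0$, and so $a_j$ tends to the identity. The last assertion follows from $v_j(z_j)\ge c\sqrt{\sigma_j}$ and the interior $C^{1,\alpha}$ estimate \cite[Theorem 8.32]{GT}.
\end{proof}

The next proposition is the heart of the proof.
\begin{prop}\label{gap}
If $3\le N\le7$, then $v_j/\sqrt{\sigma_j}\to\infty$ locally uniformly in $U$.
\end{prop}
\begin{proof}
Suppose not. By Lemma \ref{harnack} and the lower bound on $v_j$, a subsequence of $u_j:=v_j/\sqrt{\sigma_j}$ converges in $C^1_{\rm loc}(U)$ to a positive function $u$. We show that $u$ satisfies \eqref{weak-limit}, which contradicts Lemma \ref{liouville}.

Fix $z\in U$, and write $u=u(z)$ and $x_j^\pm=x_j^\pm(z)$. Note that $\nu(x_j^\pm)\to\pm e_N$. Starting from any subsequence, we apply Lemma \ref{micro} at $x_j^+$. The limit set $I$ has $(-u,0)$ as a component, and the limit set at $x_j^-$ is $\{t~|~-u-t\in I\}$. Define
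\[
I_+=\{\tau>0~|~\tau\in I\},\qquad I_-=\{\tau>0~|~-u-\tau\in I\}.
\]
Then \eqref{micro-limit} becomes
\begin{align*}
\frac{H(x_j^\pm)}{\sqrt{\sigma_j}}&\to2\int_{I_\pm}\frac{d\tau}{\tau^2}-2\int_{(0,\infty)\setminus I_\mp}\frac{d\tau}{(u+\tau)^2},\\
V(x_j^\pm)&\to4\int_{I_\pm}\frac{d\tau}{\tau^3}+4\int_{(0,\infty)\setminus I_\mp}\frac{d\tau}{(u+\tau)^3}.
\end{align*}
Each limit in the first line is at least $-2/u$. Since $\tau^{-3}\ge(u+\tau)^{-3}$, the two limits in the second line add up to at least $8\int_0^\infty(u+\tau)^{-3}\,d\tau=4/u^2$. These bounds do not depend on $I$. Hence, at every $z\in U$,
\begin{equation}\label{two-bounds}
\liminf_{j\to\infty}\frac{H(x_j^+)+H(x_j^-)}{\sqrt{\sigma_j}}\ge-\frac4u,\qquad
\liminf_{j\to\infty}\big(V(x_j^+)+V(x_j^-)\big)\ge\frac4{u^2}.
\end{equation}
Both sequences are locally uniformly bounded, by \eqref{FV-bound} and Lemma \ref{sheet}.

Let $\varphi\ge0$ be Lipschitz with compact support in $U$. We test \eqref{gap-eq} with $\varphi/\sqrt{\sigma_j}$. The first bound in \eqref{two-bounds} and the Fatou lemma give the first inequality in \eqref{weak-limit}.

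For the second, define $f(x_j^\pm(z))=\varphi(z)$, and $f=0$ on the rest of $\Sigma_j$. We insert $f$ in \eqref{stab-full}. The right side tends to $2\int|\nabla\varphi|^2$. By \eqref{two-bounds},
\[
\liminf_{j\to\infty}\int_{\Sigma_j}(|A|^2+V)f^2\ge4\int\frac{\varphi^2}{u^2}.
\]
A pair of points in the support of $f$ which lie on different graphs belongs to $\cF$, in either order. Substituting $z'=z+\sqrt{\sigma}\,h$ for the horizontal position of the lower point, we see that the second term on the left of \eqref{stab-full} is at least
\[
\frac{2\kappa}{\sigma^{(1+s)/2}}\iint\varphi(z)\,\varphi(z+\sqrt\sigma h)\,
K\Big(\frac{x_j^+(z)-x_j^-(z+\sqrt\sigma h)}{\sqrt\sigma}\Big)\,dh\,dz.
\]
The argument of $K$ converges to $(-h,u(z))$. By the Fatou lemma and \eqref{slice}, the lower limit of this expression is at least $4\int\varphi^2/u^2$. Altogether,
\[
8\int\frac{\varphi^2}{u^2}\le2\int|\nabla\varphi|^2,
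\]
which is the second inequality in \eqref{weak-limit}.
\end{proof}

\section{Curvature and separation estimates}
Here we prove both parts of Theorem \ref{thm-est} by a single blow-up. If either part is false, there are $s_j\to1$ and corresponding sets for which the supremum of $\Theta_j$ over $B_{1/2}$, respectively over the unit sphere, tends to infinity.

In case $(i)$, we choose $x_j\in\Sigma_j\cap B_{3/4}$ at which $(3/4-|x|)\Theta_j(x)$ is at least half of its supremum, and we set $\rho_j=3/4-|x_j|$. In case $(ii)$, we choose $x_j\in\Sigma_j\cap\Sp^d$ at which $\Theta_j$ is at least half of its supremum over $\Sigma_j\cap\Sp^d$, and we set $\rho_j=1$. Let $\lambda_j=\Theta_j(x_j)$. In both cases $\lambda_j\rho_j\to\infty$, and $\Theta_j\le4\lambda_j$ in $B_{\rho_j/2}(x_j)$.

We replace $E_j$ by $\lambda_j(E_j-x_j)$. The new sets satisfy (R) with $\Omega=\R^N$, and
\begin{equation}\label{normalized}
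0\in\Sigma_j,\qquad|A_j(0)|+\frac{\sqrt{\sigma_j}}{\delta_j(0)}=1.
\end{equation}
By Remark \ref{pointed}, a subsequence of $(\Sigma_j,0)$ converges to a complete, connected, two-sided, stable minimal hypersurface $L$.

We claim that $L$ is a hyperplane. In case $(i)$ this is Proposition \ref{bernstein}. In case $(ii)$ we may assume that $x_j\to e\in\Sp^d$. The rescaled cone has its vertex at $-\lambda_jx_j$, so $\nu(y)\cdot(x_j+y/\lambda_j)=0$ on $\Sigma_j$. Hence the constant vector $e$ is tangent to $L$ everywhere. By completeness, $L=L'\times\R e$, where $L'$ is a complete, connected, two-sided minimal hypersurface of $e^\perp\cong\R^{N-1}$. Testing the stability of $L$ with functions $f(y)\psi(t/R)$ and letting $R\to\infty$, we see that $L'$ is stable. Since $N-1\le6$, Proposition \ref{bernstein} applies to $L'$. This proves the claim.

After a rotation, $L=\R^d\times\{0\}$, and $\Sigma_j$ contains the graphs of functions $g_j\to0$ in $C^2_{\rm loc}(\R^d)$ with $g_j(0)=0$. In particular $A_j(0)\to0$, and \eqref{normalized} yields $\delta_j(0)/\sqrt{\sigma_j}\to1$. So one of the two open balls of radius $2\sqrt{\sigma_j}$ tangent to $\Sigma_j$ at $0$ contains a point of $\Sigma_j$. This point is not on the sheet through $0$, whose curvature is bounded. Therefore the limit boundary in Lemma \ref{micro}, taken at the origin, contains a second hyperplane $\{t=t_1\}$ with $0<|t_1|\le4$.

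Reflecting in $\{t=0\}$ if necessary, we may assume that $t_1<0$. Passing to complements if necessary, which preserves (R), we may also assume that $E_j$ lies immediately below the graph of $g_j$. We are then in the setting of Section 4 with $U=\R^d$, and $v_j(0)\le5\sqrt{\sigma_j}$ along a subsequence. This contradicts Proposition \ref{gap}, and Theorem \ref{thm-est} is proved. \qed

\section{Flatness of stable cones}
Fix $3\le N\le7$. Let $s_j\to1$ and let $E_j\subset\R^N$ be regular stable cones for the exponents $s_j$. To prove Theorem \ref{thm-cone}, it suffices to show that every such sequence contains a half-space. By Theorem \ref{thm-est} $(ii)$, the hypothesis (R) holds with $\Omega=\R^N\setminus\{0\}$.

The link $\Gamma_j:=\Sigma_j\cap\Sp^d$ is a closed embedded hypersurface of $\Sp^d$. At its points, $|A|$ and $H$ have the same values for $\Gamma_j\subset\Sp^d$ as for $\Sigma_j\subset\R^N$.

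\subsection{Limit profile of the links}
We have no uniform bound on the area of $\Gamma_j$. For this reason we use the identity of Simons at a single point instead of integrating it.

\begin{lemma}\label{link-flat}
One has $\max_{\Gamma_j}|A|\to0$.
\end{lemma}
\begin{proof}
If $d=2$, then $|A|=|H|$ and Lemma \ref{sheet} applies. Let $d\ge3$. We start from an arbitrary subsequence, and let $\Gamma_j'$ be a component of $\Gamma_j$ on which the maximum is attained.

By \eqref{dimension}, we can fix $\mu$ with $(d-2)^2/4<\mu<d-1$. Since $(d-2)^2/4$ is the best constant in the Hardy inequality, there is $\psi\in C_c^\infty(0,\infty)$ such that
\[
\int_0^\infty(\psi')^2\rho^{d-1}\,d\rho<\mu\int_0^\infty\psi^2\rho^{d-3}\,d\rho.
\]
We apply \eqref{stab-short} to $f(x)=\psi(|x|)\,w(x/|x|)$ on the cone over $\Gamma_j'$, extended by zero. For large $j$ and all smooth $w$, we get
\[
\int_{\Gamma_j'}|A|^2w^2\le(1+\ep_j)\int_{\Gamma_j'}|\nabla w|^2+\mu\int_{\Gamma_j'}w^2.
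\]
Consequently the principal eigenfunction $w_j>0$ of $(1+\ep_j)\Delta+|A|^2$ on $\Gamma_j'$ satisfies
\[
(1+\ep_j)\Delta w_j+|A|^2w_j=\mu_jw_j\quad\text{with }0\le\mu_j\le\mu.
\]
Let $y_j$ be a maximum point of $|A|/w_j$ on $\Gamma_j'$, and normalize $w_j(y_j)=1$.

By Remark \ref{pointed}, a subsequence of $(\Gamma_j',y_j)$ converges to a complete connected minimal hypersurface $(L,y)$ immersed in $\Sp^d$. By the Harnack inequality and elliptic estimates, we may assume that $w_j$ converges locally uniformly to a smooth function $w>0$ on $L$. It satisfies
\[
\Delta w+|A|^2w\le\mu w,\qquad w(y)=1,\qquad|A|\le|A(y)|\,w\quad\text{on }L.
\]
Suppose that $|A(y)|>0$. The identity of Simons \cite{Sim},
\[
\tfrac12\Delta|A|^2=|\nabla A|^2+(d-1-|A|^2)|A|^2,
\]
together with $|\nabla|A||\le|\nabla A|$, gives $\Delta|A|\ge(d-1-|A|^2)|A|$ at $y$. On the other hand, $|A|-|A(y)|w$ has a maximum at $y$, so $\Delta|A|\le(\mu-|A|^2)|A|$ at $y$. This contradicts $\mu<d-1$.

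Hence $A(y)=0$, and then $A\equiv0$ on $L$. So $L$ covers an equator $\Sp^{d-1}$. Since $d\ge3$, the equator is simply connected, and $L$ is compact. For large $j$, all of $L$ then embeds in $\Gamma_j'$. The image is open and closed, so it equals $\Gamma_j'$. The $C^2$ convergence gives $\max_{\Gamma_j'}|A|\to0$.
\end{proof}

\begin{lemma}\label{graphs}
After a rotation and along a subsequence, $\Sigma_j\setminus\{0\}$ is the union of the graphs of finitely many smooth functions $g_{j,1}<\dots<g_{j,k_j}$ on $\R^d\setminus\{0\}$. They are homogeneous of degree one and tend to $0$ in $C^2_{\rm loc}(\R^d\setminus\{0\})$, uniformly in the second index.
\end{lemma}
\begin{proof}
By Lemma \ref{link-flat}, the image of every pointed limit of the links is an equator. We pass to a subsequence and rotate so that one such image is $S=\Sp^d\cap\{t=0\}$. Any other equator meets $S$ transversally. If it arose as a pointed limit along a further subsequence, then two pieces of $\Gamma_j$ would meet transversally for large $j$. This is impossible because $\Gamma_j$ is embedded.

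Therefore the points and tangent spaces of $\Gamma_j$ converge uniformly to those of $S$. The nearest point projection $\Gamma_j\to S$ is then a local diffeomorphism between closed manifolds, and so it is a finite covering. The points in each fiber are strictly ordered by their heights, so the covering is trivial. Thus $\Gamma_j$ is a union of ordered graphs over $S$ which tend to $S$ in $C^1$. By Lemma \ref{link-flat}, they do so in $C^2$. Taking the cones over them proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm-cone}}
We first show that $k_j=1$ for large $j$. Suppose that $k_j\ge2$ along a subsequence. Passing to complements if necessary, we may assume that the region between the graphs of $g_{j,1}$ and $g_{j,2}$ lies in $E_j$. Section 4 then applies with $U=\R^d\setminus\{0\}$, $g_j=g_{j,2}$ and $v_j=g_{j,2}-g_{j,1}$.

Fix $z_0\in U$. We have $v_j(z_0)\to0$, while $v_j(z_0)/\sqrt{\sigma_j}\to\infty$ by Proposition \ref{gap}. By Lemma \ref{harnack}, a subsequence of $v_j/v_j(z_0)$ converges to a harmonic function $v\ge0$ on $U$ with $v(z_0)=1$. Since $v$ is homogeneous of degree one,
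\[
\Delta_{\Sp^{d-1}}v+(d-1)v=0\quad\text{on }\Sp^{d-1}.
\]
Integrating over the sphere gives $v\equiv0$, a contradiction.

Thus, for a fixed large $j$, either $E_j$ or its complement is the subgraph of a single function $g$, which is homogeneous of degree one and smooth outside the origin. In particular $g$ is globally Lipschitz, and $\cM g=0$ in $\R^d\setminus\{0\}$. Each derivative $w=\partial_eg$ is homogeneous of degree zero, so it attains its maximum at some point $z\neq0$. At this point the integral in \eqref{linearized} vanishes and its integrand is nonnegative. Since $\Phi'>0$, the function $w$ is constant. Hence $g$ is linear and $E_j$ is a half-space.

This shows that $N_s^*\ge8$ for $s$ close to $1$. The Simons cone in $\R^8$ is minimizing \cite{NP, PW}, and hence is a regular stable cone. Therefore $N_s^*=8$. \qed

\subsection{Proof of Corollary \ref{cor-dg}}
By Theorem \ref{thm-cone}, the hypothesis of Proposition \ref{reduction} holds for $n=7$ and $s\in(s_*,1)$. This gives the assertion for stable solutions in $\R^7$ and for monotone solutions in $\R^8$. The lower dimensions follow by adding variables on which $u$ does not depend, since this preserves both stability and monotonicity. \qed

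\end{document}
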